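\documentclass[10pt,letterpaper,reqno]{amsart}
\usepackage[left=1in,right=1in,bottom=0.8in,top=0.8in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\wY}{\widetilde Y}
\newcommand{\hY}{\widehat Y}
\newcommand{\cC}{\mathcal C}
\newcommand{\cQ}{\mathcal Q}

\title[The open KPZ equation on an expanding interval]{The open KPZ equation on an expanding interval:\\ An exact solution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, at every finite time, the law of the solution to the open Kardar--Parisi--Zhang (KPZ) equation on an interval whose length grows linearly from zero. The result holds for all speeds and all real boundary parameters. The height profile is the first curve in an infinite sequence of Brownian motions, reweighted by explicit powers of exponential functionals of their consecutive differences. Shifting these powers amounts to biasing the solution by an exponential of its height. This gives the joint law of the height and the profile, and closed formulas for an infinite family of fractional moments. At speed zero the sequence stops after two curves, and we recover the stationary measure of the open KPZ equation. The proof combines a time reversal identity, which adds one curve at a time, with an energy estimate showing that the first curve forgets the last one.
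\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Preface}

The KPZ equation \cite{KPZ} on a bounded interval with Neumann conditions at both ends, called the open KPZ equation \cite{CS,Par}, is well understood in its steady state. For every length and every pair of boundary parameters, the stationary profile is the first of two Brownian motions, reweighted by a power of an exponential functional of their difference. This description was proposed by Barraquand and Le Doussal \cite{BLD} and proved by Dunlap, Gu and Rosati \cite{DGR}. Schmid and Yang \cite{SY} recently gave a second proof through the open exclusion process.

Far less is known out of stationarity. On the line and on the half-line, the solution started from a single point has an explicit one-point law at all times \cite{ACQ,BBCW,IMS}. To our knowledge, no exact description of this kind has been available in the presence of two boundaries; see the discussion in \cite{BLD2}.

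In this article, we obtain such a description when the two boundaries start at the same point and separate at a constant speed $c>0$. The solution is not stationary, and it feels both boundaries at all times. We show that the two Brownian layers of the stationary measure are replaced by infinitely many layers, whose interaction strengths grow linearly with slope $c$. The same family of measures determines the law of the height itself.

Two limitations should be stated at the outset. Our formulas are expectations of Brownian functionals, rather than Fredholm determinants. Moreover, they do not give the finite-time law on an interval of fixed length, which we leave open.

\subsection{The open KPZ equation on an expanding interval}

Fix $c>0$ and $u,v\in\R$. For $t\ge t_0>0$ and $x\in[0,ct]$, we consider
\begin{equation}\label{eq:KPZ}
\partial_th=\tfrac12\partial_{xx}h+\tfrac12(\partial_xh)^2+\xi,\qquad
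\partial_xh\big|_{x=0}=u,\qquad \partial_xh\big|_{x=ct}=-v-c,
\end{equation}
where $\xi$ is a space-time white noise. In a frame moving with the right endpoint, the second boundary condition becomes the usual one with parameter $v$. With the convention of \cite{CS}, the function $Z=e^h$ should solve the stochastic heat equation with $\partial_xZ=(u-\frac12)Z$ at $x=0$ and $\partial_xZ=-(v+c-\frac12)Z$ at $x=ct$. The substitution
\begin{equation}\label{eq:lens}
\tau=-\frac1{c^2t},\qquad L_\tau=ct,\qquad
Z(t,x)=\sqrt{t_0/t}\;e^{-x^2/(2t)}\,Y_\tau(x/L_\tau)
\end{equation}
turns this into the equation
\begin{equation}\label{eq:SHE}
\partial_\tau Y=\tfrac12\partial_{yy}Y+\sqrt{L_\tau}\,Y\zeta,\qquad
\partial_yY\big|_{y=0}=L_\tau(u-\tfrac12)Y,\qquad
\partial_yY\big|_{y=1}=-L_\tau(v-\tfrac12)Y
\end{equation}
on $[0,1]$, where $\zeta(\tau,y)=L_\tau^{3/2}\xi(t,x)$ is again a white noise. We define the Hopf--Cole solution of \eqref{eq:KPZ} as $h=\log Z$, with $Y$ the mild solution of \eqref{eq:SHE}; see Section~\ref{sec:basic}.

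We want to start the equation at $t_0=0$. The spatial average of the noise contributes to $h$ the Gaussian variable
\[
G_{t_0}(t)=\int_{t_0}^t\frac1{cr}\int_0^{cr}\xi(r,x)\,dx\,dr,
\]
whose variance $c^{-1}\log(t/t_0)$ diverges as $t_0\downarrow0$. It does not depend on $x$, and it is the only random term which has to be removed.

\begin{proposition}\label{prop:tip}
For $t_0>0$, let $h^{t_0}$ solve \eqref{eq:KPZ} from a deterministic continuous initial condition. Suppose that $e^{h^{t_0}(t_0,\cdot)}$ has average $1$ over $[0,ct_0]$, and that the oscillation of $h^{t_0}(t_0,\cdot)$ is bounded uniformly in $t_0$. Then, for every $t>0$, the limit
\[
H(t,\cdot)=\lim_{t_0\downarrow0}\Big(h^{t_0}(t,\cdot)-G_{t_0}(t)+\frac{u+v+c}{2c}\log\frac t{t_0}\Big)
\]
exists in probability in $C([0,ct],\R)$. It does not depend on the initial conditions, it is independent of the variables $G_{t_0}(t)$, and $e^{H(t,0)}$ has finite moments of all positive orders.
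\end{proposition}

In particular, the profile $H(t,\cdot)-H(t,0)$ is the limit of $h^{t_0}(t,\cdot)-h^{t_0}(t,0)$, with no renormalization.

\subsection{The multi-layer measure and the law of the solution}

For a function $f$ on $[0,L]$, we write $\langle f\rangle=L^{-1}\int_0^Lf(x)\,dx$.

\begin{definition}\label{def:layers}
Fix $L>0$ and $s\ge0$. For $j\in\mathbb N$, set
\begin{equation}\label{eq:lambda}
\lambda_j=jc-s+(u+v)\mathbf 1_{\{j\text{ odd}\}},\qquad v_j=(-1)^{j-1}v.
\end{equation}
Let $\P_{\rm BM}$ be the law of $k$ independent standard Brownian motions $B_1,\dots,B_k$ on $[0,L]$ started at $0$. Given $\eta\in C([0,L],\R)$, put $B_{k+1}=\eta$ and define the probability measure $\P^{s}_{L,k,\eta}$ by
\begin{equation}\label{eq:layers}
\frac{d\P^{s}_{L,k,\eta}}{d\P_{\rm BM}}(B_1,\dots,B_k)
=\frac1{\mathcal Z^{s}_{L,k,\eta}}\prod_{j=1}^k e^{-(c+v_j)B_j(L)}\big\langle e^{B_{j+1}-B_j}\big\rangle^{-\lambda_j}.
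\end{equation}
\end{definition}

If we set $c=s=0$, then $\lambda_1=u+v$ and $\lambda_2=0$. The first two curves then decouple from the others, and their law is the two-layer measure of \cite{BLD,DGR,SY}. For $c>0$, we have to send $k$ to infinity.

\begin{proposition}\label{prop:limit}
As $k\to\infty$, the law of $B_1$ under $\P^s_{L,k,\eta}$ converges in total variation, uniformly in $\eta$. The limit $\P^s_L$ does not depend on $\eta$.
\end{proposition}

We write $\E^s_L$ for the expectation under $\P^s_L$. The following is our main result.

\begin{theorem}\label{thm:main}
Let $c>0$, $u,v\in\R$ and $t>0$.
\begin{enumerate}
\item The profile $H(t,\cdot)-H(t,0)$ has the law $\P^0_{ct}$. More generally, for every $s\ge0$ and every bounded measurable $F$,
\begin{equation}\label{eq:main1}
\E\Big[e^{sH(t,0)}F\big(H(t,\cdot)-H(t,0)\big)\Big]=\E\big[e^{sH(t,0)}\big]\;\E^s_{ct}\big[F(B_1)\big].
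\end{equation}
\item For a curve $B_1$ on $[0,L]$, let $w(x)=e^{B_1(x)+cx^2/(2L)}$ and
\[
\Phi_s=\frac{s(s-1)}2\Big(\frac{\langle w^2\rangle}{\langle w\rangle^2}-1\Big)
-\frac s2\Big(u-\frac12\Big)\Big(\frac{w(0)}{\langle w\rangle}-1\Big)
-\frac s2\Big(v-\frac12\Big)\Big(\frac{w(L)}{\langle w\rangle}-1\Big).
\]
Then, for every $s\ge0$,
\begin{equation}\label{eq:main2}
\E\big[e^{sH(t,0)}\big]=\frac1{\E^s_{ct}[\langle w\rangle^s]}
\exp\bigg(\int_0^{ct}\frac{\E^s_L[\langle w\rangle^s\,\Phi_s]}{\E^s_L[\langle w\rangle^s]}\,\frac{dL}{cL}\bigg).
\end{equation}
\end{enumerate}
\end{theorem}

A finite measure on $\R$ is determined by its Laplace transform on $[0,\infty)$. Hence \eqref{eq:main1} and \eqref{eq:main2} determine the law of the whole function $H(t,\cdot)$.

When $\lambda_k=0$, the measure \eqref{eq:layers} does not depend on $\eta$, and no limit is needed. For even $k$, this happens at $s=kc$, and the corresponding moment is then the normalizing constant itself, up to an explicit factor.

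\begin{theorem}\label{thm:moments}
Let $c>0$, $u,v\in\R$ and $t>0$. For every even $k\in\mathbb N$ and $s=kc$,
\begin{equation}\label{eq:moments}
\E\big[e^{sH(t,0)}\big]=e^{-st(\frac1{24}+\frac{c^2}3)}\;\mathcal Z^s_{ct,k,0}.
\end{equation}
\end{theorem}

For example, take $k=2$, $u>c$ and $v>0$. The processes $B_1+B_2$ and $B_1-B_2$ are independent under $\P_{\rm BM}$, so $\mathcal Z^{2c}_{ct,2,0}$ is $e^{c^3t}(ct)^{u+v-c}$ times the normalization of the stationary two-layer measure with parameters $(u-c,v)$. The integral formula for the latter from \cite{BLD,BKWW} gives
\[
\E\big[e^{2cH(t,0)}\big]=\frac{e^{c^3t/3-ct/12}\,(ct)^{u+v-c}}{4\pi\,\Gamma(u+v-c)}
\int_{\R}\bigg|\frac{\Gamma(u-c+\mathrm iz)\,\Gamma(v+\mathrm iz)}{\Gamma(2\mathrm iz)}\bigg|^2e^{-ctz^2}\,dz .
\]

\subsection{Related works}

The stationary measure of the open KPZ equation was first characterized by Corwin and Knizel \cite{CK} for $u+v\ge0$, and its Brownian form was found in \cite{BLD,BKWW}. Barraquand, Corwin and Yang \cite{BCY} derived it for all parameters from a two-layer Gibbs measure for the log-gamma polymer on a strip, assuming the convergence of this polymer to the open KPZ equation. The unconditional proofs are in \cite{DGR,SY}. Our argument contains a further one, see Remark~\ref{rem:stationary}, and Proposition~\ref{prop:polymer} supplies a convergence result of the kind assumed in \cite{BCY}.

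On a fixed interval, the known results on the dynamics concern long times or orders of magnitude. Barraquand and Le Doussal \cite{BLD2} predicted the growth rates of all cumulants, and Contreras Hip, Das and Zitridis \cite{CDZ} bounded the variance of the stationary height. Prolhac \cite{Pro} studied the leading correction to stationarity for the open totally asymmetric exclusion process, through expansions in several Brownian paths.

The closest exactly solvable models are discrete. Last passage percolation on a strip with geometrically decaying parameters is described by the free boundary Schur process of Betea, Bouttier, Nejjar and Vuleti\'c \cite{BBNV,BBNV2}. Its $q$-Whittaker and Hall--Littlewood versions were studied by He and Wheeler \cite{HW}. Letting the parameters of a polymer drift along the strip is modeled on these works. The substitution \eqref{eq:lens} was used on the line by Barraquand, Le Doussal and Rosso \cite{BLR} to study noise with a time-dependent strength. Infinite families of Brownian curves with exponential interactions go back to the KPZ line ensemble of Corwin and Hammond \cite{CH}.

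\subsection{Strategy for the proof}

The first ingredient is a time reversal identity. Relative to a suitably tilted Wiener measure, reversing time in \eqref{eq:SHE} exchanges $Y$ with $1/Y$ and $(u,v)$ with $(-u,-v)$. Time reversal also underlies the approach of \cite{DGR} on a fixed interval. We prove our identity for a log-gamma polymer with drifting parameters, where it reduces to two Gamma integrals. These are one-layer versions of the local identities in \cite{BCY}, and they express the Burke property of \cite{Sep}.

Together with the symmetry of the heat kernel, time reversal allows us to place a Brownian curve on top of an arbitrary solution and to obtain a new solution. In doing so, the exponent $s$ changes by $c+u+v$. After $k$ steps we arrive at \eqref{eq:layers}, with a random last curve $\eta$ about which we know nothing.

The second ingredient shows that this curve does not matter. Deep layers interact through convex potentials, so we can couple two Langevin dynamics, as Funaki and Spohn did for gradient interfaces \cite{FS}. An energy inequality of Caccioppoli type then shows that the influence of $\eta$ decays like a stretched exponential in $k$, uniformly in $\eta$.

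\subsection{Outline of the paper}

Section~\ref{sec:SHE} treats equation \eqref{eq:SHE} and its polymer approximation, and contains the proof of Proposition~\ref{prop:tip}. Section~\ref{sec:reversal} is devoted to time reversal and to the addition of a layer. We prove Proposition~\ref{prop:limit} in Section~\ref{sec:layers}, and Theorems~\ref{thm:main} and~\ref{thm:moments} in Section~\ref{sec:proofs}.

\section{The stochastic heat equation on the unit interval}\label{sec:SHE}

\subsection{Basic notations and estimates}\label{sec:basic}

Unless stated otherwise, in Sections~\ref{sec:SHE} and~\ref{sec:reversal} we allow
\[
L_\tau=(a-c\tau)^{-1}\qquad\text{with }a,c\ge0,
\]
on a time interval $[\tau_0,\tau_1]$ where $a-c\tau>0$. The expanding interval corresponds to $a=0$, and an interval of fixed length to $c=0$. We write
\begin{equation}\label{eq:LambdaDelta}
\Lambda=\int_{\tau_0}^{\tau_1}L_\tau\,d\tau,\qquad \Delta=\int_{\tau_0}^{\tau_1}L_\tau^2\,d\tau .
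\end{equation}
Since $\partial_\tau L=cL^2$, we have $L_{\tau_1}/L_{\tau_0}=e^{c\Lambda}$ and $L_{\tau_1}-L_{\tau_0}=c\Delta$. In the setting of \eqref{eq:lens}, $\Delta$ is the elapsed time $t-t_0$.

Let $p_\tau(y,z)$ be the Neumann heat kernel of $\frac12\partial_{yy}$ on $[0,1]$, and let $\theta=\frac12(u-\frac12)\delta_0+\frac12(v-\frac12)\delta_1$. A mild solution of \eqref{eq:SHE} is an adapted process with
\begin{equation}\label{eq:mild}
Y_\tau(y)=p_{\tau-\tau_0}Y_{\tau_0}(y)+\int_{\tau_0}^\tau\!\int_0^1p_{\tau-\sigma}(y,z)Y_\sigma(z)\,\Xi(d\sigma,dz),
\qquad \Xi=\sqrt{L_\sigma}\,\zeta-L_\sigma\,d\sigma\,\theta(dz).
\end{equation}
Initial conditions are continuous, and independent of the noise after time $\tau_0$.

We denote by $\wY$ the solution of \eqref{eq:mild} with $\Xi$ replaced by $\Xi^\circ$, where integrating a function against $\Xi^\circ$ means subtracting its spatial average and then integrating against $\Xi$. If $Y$ and $\wY$ have the same initial condition, It\^o's formula gives
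\begin{equation}\label{eq:zeromode}
Y_{\tau_1}=\wY_{\tau_1}\exp\Big(G-\frac{u+v}2\Lambda\Big),\qquad G=\int_{\tau_0}^{\tau_1}\!\int_0^1\sqrt{L_\sigma}\,\zeta(d\sigma,dz).
\end{equation}
The variable $G$ is centered Gaussian with variance $\Lambda$, and it is independent of $\wY$.

Throughout, $q\ge100$ is arbitrary, and $\|Y_\tau\|_q=\sup_y\E[|Y_\tau(y)|^q]^{1/q}$. The supremum norm on $[0,1]$ is denoted by $\|\cdot\|_\infty$.

\begin{lemma}\label{lem:basic}
If $\|Y_{\tau_0}\|_q<\infty$, then \eqref{eq:mild} has a unique solution with $\sup_\tau\|Y_\tau\|_q<\infty$. Let $[R]$ be the H\"older norm with exponent $1/10$ of $R_\tau=Y_\tau-p_{\tau-\tau_0}Y_{\tau_0}$ on $[\tau_0,\tau_1]\times[0,1]$. Then
\[
\E\big[[R]^q\big]^{1/q}\le C\sqrt{L_{\tau_1}}\,\|Y_{\tau_0}\|_q,
\]
where $C$ depends only on $q,u,v$ and on upper bounds for $\tau_1-\tau_0$ and $L_{\tau_1}$. The same holds for $\wY$.
\end{lemma}

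\begin{proof}
For $0<\tau\le\tau'$ in a bounded set and $d=|y-y'|+|\tau-\tau'|^{1/2}$, we have
\begin{equation}\label{eq:kernel}
p_\tau(y,z)\le C\tau^{-1/2},\qquad |p_\tau(y,z)-p_{\tau'}(y',z)|\le C\tau^{-3/4}d^{1/2}.
\end{equation}
The first bound and the Burkholder--Davis--Gundy inequality give
\[
\|Y_\tau\|_q^2\le C\|Y_{\tau_0}\|_q^2+C\int_{\tau_0}^\tau(\tau-\sigma)^{-1/2}\|Y_\sigma\|_q^2\,d\sigma .
\]
Picard iteration and Gronwall's lemma now yield existence, uniqueness and $\sup_\tau\|Y_\tau\|_q\le C\|Y_{\tau_0}\|_q$. The squared $L^2(dz)$ norm of the difference in \eqref{eq:kernel} is at most twice its supremum. Hence the increments of $R$ are bounded in $L^q$ by $C\sqrt{L_{\tau_1}}\,d^{1/4}\|Y_{\tau_0}\|_q$, and we conclude by Kolmogorov's criterion.
\end{proof}

\subsection{The log-gamma polymer with drifting parameters}\label{sec:polymer}

For large $N\in\mathbb N$, consider the sites $(n,i)\in\mathbb Z\times\{0,\dots,N\}$ with $n+i$ even. We call $n$ the level of the site. Set
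\[
\alpha_n=Na-\frac{cn}N,\qquad \beta_n=\frac{\alpha_{n-1}+\alpha_n}2,\qquad r_n=\beta_n-\frac12 .
\]
All three quantities equal $N/L_{n/N^2}+O(1)$. The partition function of the polymer evolves by
\begin{equation}\label{eq:polymer}
Z(n+1,i)=\frac1{\Gamma_{n,i}}\sum_{j=i\pm1,\ 0\le j\le N}Z(n,j),
\end{equation}
where the $\Gamma_{n,i}$ are independent Gamma variables. Their shape parameter is $2\beta_n$ for $0<i<N$, it is $\beta_n+u$ for $i=0$, and it is $\beta_n+v$ for $i=N$. Choose levels $n_0,n_1$ with $n_j/N^2\to\tau_j$, and let
\[
Y^N(n,i)=Z(n,i)\prod_{m=n_0}^{n-1}r_m .
\]
We regard $Y^N$ as a continuous function of $(n/N^2,i/N)$ by linear interpolation.

\begin{proposition}\label{prop:polymer}
Suppose that the deterministic initial conditions $Y^N(n_0,\cdot)$ converge uniformly to $Y_{\tau_0}$. Then $Y^N$ converges in law, in the uniform topology, to the solution $Y$ of \eqref{eq:mild}.
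\end{proposition}

\begin{proof}
We use the martingale method of \cite{BG}. Let $P$ be the transition matrix of the simple random walk on $\{0,\dots,N\}$ which jumps inward from the endpoints. Then $Y^N(n+1,i)=\omega(n,i)\,PY^N(n,\cdot)(i)$ with independent weights $\omega(n,i)$. Writing $L=L_{n/N^2}$, we have
\[
\E\,\omega(n,i)=1\quad\text{and}\quad \operatorname{Var}\omega(n,i)=\frac L{2N}+O(N^{-2})\qquad\text{for }0<i<N .
\]
At the boundary, $\E\,\omega(n,0)=1-(u-\frac12)L/N+O(N^{-2})$, and similarly at $i=N$ with $v$ in place of $u$. At every site, $\omega-\E\,\omega$ is $O(N^{-1/2})$ in $L^q$.

\medskip\noindent\textbf{Step 1.} We first show tightness. Duhamel's formula reads
\[
Y^N(n,\cdot)=P^{n-n_0}Y^N(n_0,\cdot)+\sum_{m=n_0}^{n-1}P^{n-m-1}\big[(\omega(m,\cdot)-1)\,PY^N(m,\cdot)\big].
\]
The first term converges uniformly to $p_{\tau-\tau_0}Y_{\tau_0}$. For $n\le n'=O(N^2)$ and $n+i\equiv n'+i'$ modulo $2$, the local limit theorem and the method of images give
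\[
P^n(i,j)\le C(n+1)^{-1/2},\qquad |P^n(i,j)-P^{n'}(i',j)|\le C(n+1)^{-3/4}\big(|i-i'|+|n-n'|^{1/2}\big)^{1/2}.
\]
Split $\omega-1$ into $\omega-\E\,\omega$ and $\E\,\omega-1$. The first part produces a martingale whose coefficients have squared $L^q$ norm $O(1/N)$. The second part is $O(1/N)$ and is supported on the two boundary sites. The computation in Lemma~\ref{lem:basic} therefore applies, with the discrete Burkholder inequality. It shows that $Y^N$ is bounded in $L^q$, and that the sum in Duhamel's formula has H\"older norm bounded in $L^q$, uniformly in $N$.

\medskip\noindent\textbf{Step 2.} We now identify the limit points. Let $\varphi$ be smooth with $\varphi'(0)=\varphi'(1)=0$. Put $S_n=\frac2N\sum_i'\varphi(i/N)Y^N(n,i)$, where the sum runs over the sites of level $n$, and the prime means that $i=0$ and $i=N$ have weight $\frac12$. These weights are reversible for $P$, so
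\[
S_{n+1}-S_n=\frac2N\sum\nolimits_i'(P\varphi-\varphi)\,Y^N(n,i)+\frac2N\sum\nolimits_i'\varphi\,(\omega(n,i)-1)\,PY^N(n,\cdot)(i).
\]
Here $P\varphi-\varphi=\varphi''/(2N^2)+O(N^{-3})$ at all sites, and each boundary site is updated at every second step. By Step 1, for every limit point $Y$, the process
\[
\int_0^1Y_\tau\varphi\,dy-\int_{\tau_0}^\tau\Big(\frac12\int_0^1Y_\sigma\varphi''\,dy-L_\sigma\,\theta(Y_\sigma\varphi)\Big)d\sigma
\]
is a continuous martingale with bracket $\int_{\tau_0}^\tau L_\sigma\int_0^1Y_\sigma^2\varphi^2\,dy\,d\sigma$. By the representation theorem for martingale measures (see \cite{BG} and the references there), $Y$ solves \eqref{eq:mild} for a white noise on an extended probability space. Lemma~\ref{lem:basic} determines its law.
\end{proof}

We write $\hY$ for the solution of \eqref{eq:SHE} run backward in time, from $\tau_1$ to $\tau_0$. In other words, $\sigma\mapsto\hY_{\tau_1-\sigma}$ solves \eqref{eq:SHE} with the coefficient $L_{\tau_1-\sigma}$. Lemma~\ref{lem:basic} and Proposition~\ref{prop:polymer} hold for $\hY$ with the same proofs.

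\begin{lemma}\label{lem:positive}
Let $Y_{\tau_0}$ and $\hY_{\tau_1}$ be deterministic and strictly positive. Then $Y$ and $\hY$ are almost surely strictly positive on $[\tau_0,\tau_1]\times[0,1]$. If they have the same boundary parameters, then $\int_0^1Y_{\tau_1}\hY_{\tau_1}\,dy$ and $\int_0^1Y_{\tau_0}\hY_{\tau_0}\,dy$ have the same law.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:polymer}, the equation preserves nonnegativity, and hence also order. For strict positivity we argue as in \cite{Mue}. Divide $[\tau_0,\tau_1]$ into $n$ equal intervals. By Lemma~\ref{lem:basic} and Markov's inequality, the solution started from the constant $1$ at the beginning of an interval stays above $\frac12$ on this interval, except with probability $O(n^{-2})$. Thus $\inf Y\ge2^{-n}\inf Y_{\tau_0}$ with probability $1-O(1/n)$. The same argument applies to $\hY$.

Iterating \eqref{eq:mild} expands $\int Y_{\tau_1}\hY_{\tau_1}\,dy$ as an $L^2$-convergent series, whose $n$th term is the integral of
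\[
(p_{\tau_1-\sigma_n}\hY_{\tau_1})(z_n)\,p_{\sigma_n-\sigma_{n-1}}(z_n,z_{n-1})\cdots p_{\sigma_2-\sigma_1}(z_2,z_1)\,(p_{\sigma_1-\tau_0}Y_{\tau_0})(z_1)
\]
against $\prod_i\Xi(d\sigma_i,dz_i)$ over $\sigma_1<\dots<\sigma_n$. The kernel $p$ is symmetric, and the law of white noise is invariant under time reflection. Read from left to right, the same series is therefore the expansion of $\int Y_{\tau_0}\hY_{\tau_0}\,dy$.
\end{proof}

\subsection{The solution started at time zero}

In this subsection, $a=0$ and $c>0$, so that $t_0\downarrow0$ corresponds to $\tau_0\to-\infty$.

\begin{lemma}\label{lem:tip}
There is a continuous, strictly positive solution $(\wY^*_\tau)_{\tau<0}$ of the equation driven by $\Xi^\circ$ with the following properties. First, $\|\wY^*_\tau-1\|_\infty\to0$ in $L^q$ as $\tau\to-\infty$. Second, let $\wY^{\tau_0}$ be solutions started at time $\tau_0$, such that $\|\wY^{\tau_0}_{\tau_0}\|_q$ stays bounded and $\int_0^1\wY^{\tau_0}_{\tau_0}\,dy\to1$ in $L^q$ as $\tau_0\to-\infty$. Then $\|\wY^{\tau_0}_\tau-\wY^*_\tau\|_\infty\to0$ in $L^q$ for every $\tau<0$.
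\end{lemma}

\begin{proof}
Fix $\tau_1<0$. We claim that every solution satisfies
\begin{equation}\label{eq:uniform}
\|\wY_\tau-p_{\tau-\tau_0}\wY_{\tau_0}\|_q\le C\sqrt{L_\tau}\,\|\wY_{\tau_0}\|_q\qquad\text{for all }\tau_0\le\tau\le\tau_1,
\end{equation}
with $C$ independent of $\tau_0$ and $\tau$.

Write $\wY_\sigma=m_\sigma+f_\sigma$, where $m_\sigma$ is the spatial average, and let $K=\sup_{\tau_0\le\sigma\le\tau}\|\wY_\sigma\|_q$. The function $f$ is given by \eqref{eq:mild} with the kernel $p_\sigma-1$, which is bounded by $C\sigma^{-1/2}e^{-\sigma}$. As $L$ is increasing, we obtain
\[
\|f_\sigma-p_{\sigma-\tau_0}f_{\tau_0}\|_q\le CK\sqrt{L_\sigma},\qquad \|f_\sigma\|_q\le CK\big(e^{-(\sigma-\tau_0)}+\sqrt{L_\sigma}\big).
\]
Since $\Xi^\circ$ annihilates functions that are constant in space, $m_\tau-m_{\tau_0}$ is the integral of $f$ against $\Xi^\circ$. Hence
\[
\|m_\tau-m_{\tau_0}\|_q\le C\Big(\int_{\tau_0}^\tau L_\sigma\|f_\sigma\|_q^2\,d\sigma\Big)^{1/2}+C\int_{\tau_0}^\tau L_\sigma\|f_\sigma\|_q\,d\sigma\le CK\sqrt{L_\tau},
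\]
where we used $\int_{-\infty}^\tau L_\sigma^2\,d\sigma=L_\tau/c$ and $\int_{-\infty}^\tau L_\sigma^{3/2}\,d\sigma=2\sqrt{L_\tau}/c$. For $\tau$ below a threshold that does not depend on $\tau_0$, these bounds imply $K\le2\|\wY_{\tau_0}\|_q$. On the remaining compact time interval, we bound $K$ by Lemma~\ref{lem:basic}. This proves \eqref{eq:uniform}.

Let $U^{\tau_0}$ be the solution started from the constant $1$ at time $\tau_0$. By \eqref{eq:uniform}, $\|U^{\tau_0}_\tau-1\|_q\le C\sqrt{L_\tau}$. For $\tau_0'<\tau_0$, the difference $U^{\tau_0'}-U^{\tau_0}$ is a solution whose value at time $\tau_0$ has norm $O(\sqrt{L_{\tau_0}})$. By \eqref{eq:uniform} again, $U^{\tau_0}_\tau$ converges in $\|\cdot\|_q$ to a limit $\wY_\tau^*$, which is a solution with $\|\wY^*_\tau-1\|_q\le C\sqrt{L_\tau}$.

For $\wY^{\tau_0}$ as in the statement, \eqref{eq:uniform} gives $\|\wY^{\tau_0}_{\tau_0/2}-1\|_q\to0$. Comparing with $U^{\tau_0/2}$, we get $\|\wY^{\tau_0}_\tau-\wY^*_\tau\|_q\to0$. Lemma~\ref{lem:basic}, applied on $[\tau-1,\tau]$, upgrades both convergences to the supremum norm. Finally, $\wY^*_\sigma\ge\frac12$ with probability tending to $1$ as $\sigma\to-\infty$. So $\wY^*$ is strictly positive by Lemma~\ref{lem:positive} and \eqref{eq:zeromode}.
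\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tip}]
Under \eqref{eq:lens}, we have $\Lambda=c^{-1}\log(t/t_0)$ and $G=G_{t_0}(t)$. By \eqref{eq:zeromode}, the expression whose limit we seek equals $\log\wY^{\tau_0}_\tau(x/L_\tau)-x^2/(2t)$. Since $x^2/(2t_0)\le c^2t_0/2$ on $[0,ct_0]$, the initial conditions satisfy the assumptions of Lemma~\ref{lem:tip}. All claims follow, with
\begin{equation}\label{eq:H}
H(t,x)=\log\wY^*_\tau(x/L_\tau)-\frac{x^2}{2t}.\qedhere
\end{equation}
\end{proof}

\section{Time reversal and the addition of a layer}\label{sec:reversal}

Let $\cC_0$ be the space of continuous functions on $[0,1]$ that vanish at $0$. For a positive function $Y$, we write $\pi Y=\log Y-\log Y(0)\in\cC_0$. Let $W_L$ be the law of a Brownian motion on $[0,1]$ started at $0$ with variance $L$ per unit length, and define the finite measure
\begin{equation}\label{eq:m}
M^v_\tau(dg)=\exp\Big(-c\int_0^1g\,dy-vg(1)\Big)W_{L_\tau}(dg).
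\end{equation}
Its total mass is $\exp\big(\frac12L_\tau(c^2/3+cv+v^2)\big)$.

\begin{proposition}\label{prop:reversal}
Let $s\in\R$ and $s'=s-c-u-v$. Given $g\in\cC_0$, let $Y$ have parameters $(u,v)$ and $Y_{\tau_0}=e^g$, and let $\hY$ have parameters $(-u,-v)$ and $\hY_{\tau_1}=e^{-g}$. Then, for all measurable $\varphi,\psi\ge0$ on $\cC_0$,
\begin{equation}\label{eq:reversal}
\int M^v_{\tau_0}(dg)\,\varphi(g)\,\E\big[Y_{\tau_1}(0)^s\psi(\pi Y_{\tau_1})\big]
=K\int M^v_{\tau_1}(dg)\,\psi(g)\,\E\big[\hY_{\tau_0}(0)^{s'}\varphi(-\pi\hY_{\tau_0})\big],
\end{equation}
where
\begin{equation}\label{eq:K}
\log K=\frac{s+s'}2\,c\Lambda+\Big(\frac{u^3+v^3}6-\frac{s-s'}{24}\Big)\Delta .
\end{equation}
\end{proposition}

\begin{proof}
We proceed in four steps.

\medskip\noindent\textbf{Step 1.} We begin with an exact identity for the polymer. The sites of levels $n$ and $n+1$ form a zigzag path across the strip, with one site for each $i\in\{0,\dots,N\}$. Let $g_i$ be the value of $\log Z$ at this site. For an edge $e$ of the path, let $d_e$ be the value at its endpoint of level $n+1$ minus the value at its endpoint of level $n$. With $\gamma=-c/N=\alpha_n-\alpha_{n-1}$, define the $\sigma$-finite measure
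\[
\mathfrak m_n(dg)=\prod_e\exp\big(-\alpha_nd_e-e^{-d_e}\big)\cdot\exp\Big(\gamma\sum\nolimits'_ig_i-ug_0-vg_N\Big)\,dg
\]
on $\R^{N+1}$. As before, the prime gives weight $\frac12$ to $i=0$ and $i=N$.

In passing from the path $n-1$ to the path $n$, we keep the values at level $n$ and replace those at level $n-1$ by values at level $n+1$. Each edge has exactly one endpoint at level $n$. Given the values at level $n$, the other coordinates are therefore independent, under both $\mathfrak m_{n-1}$ and $\mathfrak m_n$.

Consider a bulk site whose neighbors at level $n$ have the values $b$ and $b'$. Its old value $\kappa$ and its new value $\nu$ have the respective weights
\[
e^{-\alpha_{n-1}(b+b')}\,e^{2\beta_n\kappa}\exp\big(-e^\kappa(e^{-b}+e^{-b'})\big)
\quad\text{and}\quad
e^{\alpha_n(b+b')}\,e^{-2\beta_n\nu}\exp\big(-e^{-\nu}(e^b+e^{b'})\big).
\]
Both have the integral $\Gamma(2\beta_n)\,e^{\alpha_n(b+b')}(e^b+e^{b'})^{-2\beta_n}$. At the site $i=0$, with neighbor $b$, the weights are
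\[
e^{-\alpha_{n-1}b}\,e^{(\beta_n-u)\kappa}\exp(-e^{\kappa-b})
\quad\text{and}\quad
e^{\alpha_nb}\,e^{-(\beta_n+u)\nu}\exp(-e^{b-\nu}).
\]
Their integrals are $\Gamma(\beta_n-u)\,e^{(\gamma/2-u)b}$ and $\Gamma(\beta_n+u)\,e^{(\gamma/2-u)b}$. The site $i=N$ is analogous.

After normalization, the weights of the new values give the rule \eqref{eq:polymer}, whose transition kernel we call $\mathsf P_n$. The weights of the old values give the same rule for $1/Z$, from level $n$ to level $n-1$, with $(u,v)$ replaced by $(-u,-v)$. We call this kernel $\widehat{\mathsf P}_n$. We have shown that
\begin{equation}\label{eq:local}
\mathfrak m_{n-1}(dg)\,\mathsf P_n(g,dg')=C_n\,\mathfrak m_n(dg')\,\widehat{\mathsf P}_n(g',dg).
\end{equation}
The constant $C_n$ contains a factor $\Gamma(\beta_n-u)/\Gamma(\beta_n+u)$ if the site $0$ is updated, a factor $\Gamma(\beta_n-v)/\Gamma(\beta_n+v)$ if the site $N$ is updated, and nothing else.

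\medskip\noindent\textbf{Step 2.} We now pass to the limit. Compose \eqref{eq:local} from $n_0$ to $n_1$, and change coordinates from $\log Z$ to $\log Y^N$, which is a deterministic shift at each level. In these coordinates, $\mathfrak m_n$ is a constant multiple of a measure $\bar{\mathfrak m}_n$ of the following form. We take Lebesgue measure for $g_0$ and a random walk for the increments, and we multiply by $\exp(\gamma\sum'g_i-ug_0-vg_N)$. The increments are independent copies of $\log(r_n/\Gamma)$ with alternating signs, where $\Gamma$ is a Gamma variable of shape $\alpha_n$. Their variance is $L_{n/N^2}/N+O(N^{-2})$, and their means are $O(1/N)$ and cancel in pairs.

By Donsker's theorem, when $n/N^2\to\tau$, the measures $\bar{\mathfrak m}_n$ converge to the law $\bar{\mathfrak m}_\tau$ of $z+g$ under
\[
e^{-(c+u+v)z}\,dz\otimes M^v_\tau(dg).
\]
The convergence holds for bounded continuous test functions with bounded support in $C([0,1],\R)$, since the exponential factor is bounded on such a support.

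Under the forward kernels, $Y^N$ converges by Proposition~\ref{prop:polymer}. Under the backward kernels, $N/(r_nY^N(n,i))$ obeys the normalized recursion of Section~\ref{sec:polymer} in reversed time, with parameters $(-u,-v)$. It thus converges to a solution $\hY$. Note that $N/r_n\to L_\tau$. For test functions $\Phi,\Psi$ as above, we obtain
\begin{equation}\label{eq:sigmafinite}
\int\bar{\mathfrak m}_{\tau_0}(dg)\,\Phi(g)\,\E\big[\Psi(\log Y_{\tau_1})\big]
=C\int\bar{\mathfrak m}_{\tau_1}(dg)\,\Psi(g)\,\E\big[\Phi(-\log\hY_{\tau_0}-c\Lambda)\big],
\end{equation}
with $Y_{\tau_0}=e^g$ and $\hY_{\tau_1}=e^{-g}$. Here $C\in(0,\infty)$ is the limit of the discrete constants. This limit exists because both integrals converge, and both limits are positive for suitable $\Phi$ and $\Psi$. Such test functions determine measures that are finite on bounded sets, so \eqref{eq:sigmafinite} extends to all measurable $\Phi,\Psi\ge0$.

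\medskip\noindent\textbf{Step 3.} We integrate out the height. For $g\in\cC_0$, let $\Phi(z+g)=e^{-s'z}\varphi(g)$ and $\Psi(z+g)=\mathbf 1_{[0,1]}(z)\psi(g)$. Since the equations are linear, the integral over $z$ gives the factor $\int_0^1e^{-sz}dz$ on both sides of \eqref{eq:sigmafinite}. What remains is \eqref{eq:reversal}, with $K=Ce^{s'c\Lambda}$.

\medskip\noindent\textbf{Step 4.} It remains to compute $C$. An update of the site $0$ moves it from level $n-1$ to level $n+1$. Taking the change of coordinates into account, it contributes the factor $(r_{n-1}r_n)^u\,\Gamma(\beta_n-u)/\Gamma(\beta_n+u)$ to the discrete constant. Apart from the analogous factors at the site $N$, nothing else in this constant depends on $(u,v)$. By Stirling's formula,
\[
\log\frac{\Gamma(\beta+u)}{\Gamma(\beta-u)}=2u\log\Big(\beta-\frac12\Big)+\Big(\frac u{12}-\frac{u^3}3\Big)\frac1{\beta^2}+O(\beta^{-3}).
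\]
Hence the logarithm of our factor is $N^{-2}\big(ucL+(u^3/3-u/12)L^2\big)+O(N^{-3})$, where $L=L_{n/N^2}$. Summing over every second step gives
\begin{equation}\label{eq:C}
\log C=\frac{u+v}2\,c\Lambda+\Big(\frac{u^3+v^3}6-\frac{u+v}{24}\Big)\Delta+C_0,
\end{equation}
where $C_0$ does not depend on $(u,v)$.

To find $C_0$, take $u=\frac12$, $v=\frac12-c$, $s=1$ and $\varphi=\psi=1$, so that $s'=0$ and $K=C$. Under the normalized measure $M^v_{\tau_0}$, the mean of $e^{g(y)}$ is $e^{cL_{\tau_0}y^2/2}$. The function $\sqrt{L_\tau}\,e^{cL_\tau y^2/2}$ solves \eqref{eq:SHE} without noise. The left side of \eqref{eq:reversal} is therefore $e^{c\Lambda/2}$ times the mass of $M^v_{\tau_0}$, and the right side is $C$ times the mass of $M^v_{\tau_1}$. Thus
\[
\log C=\frac{c\Lambda}2-\frac{c\Delta}2\Big(\frac{c^2}3-\frac c2+\frac14\Big)
\]
for these parameters. Comparing with \eqref{eq:C}, we get $C_0=c^2\Lambda/2-c\Delta/24$. This gives \eqref{eq:K}.
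\end{proof}

We next use time reversal to build new solutions from old ones. For $s\in\R$, define a kernel on $\cC_0$ by
\begin{equation}\label{eq:T}
T^{u,v}_s\psi(g)=e^{s\Delta/24}\,\E\big[\wY_{\tau_1}(0)^s\,\psi(\pi\wY_{\tau_1})\big],\qquad \wY_{\tau_0}=e^g,
\end{equation}
where $\wY$ has the parameters $(u,v)$. For a measure $\nu$ on $\cC_0$, let
\[
(Q^{v,s'}_\tau\nu)(dg)=M^v_\tau(dg)\int\nu(d\eta)\Big(\int_0^1e^{\eta-g}\,dy\Big)^{s'}.
\]
All measures and kernels are allowed to have infinite mass. The integrands are nonnegative, so Tonelli's theorem applies throughout.

\begin{proposition}\label{prop:add}
For $s'=s-c-u-v$ and every measure $\nu$ on $\cC_0$,
\[
\big(Q^{v,s'}_{\tau_0}\nu\big)\,T^{u,v}_s=e^{(u^3+v^3)\Delta/6}\;Q^{v,s'}_{\tau_1}\big(\nu\,T^{-u,-v}_{s'}\big).
\]
\end{proposition}

\begin{proof}
By linearity, we may take $\nu=\delta_\eta$. Apply Proposition~\ref{prop:reversal} with $\varphi(g)=(\int e^{\eta-g}dy)^{s'}$. The expectation on the right side of \eqref{eq:reversal} becomes $\E[(\int\hY_{\tau_0}e^\eta\,dy)^{s'}]$. By Lemma~\ref{lem:positive}, it equals $\E[(\int e^{-g}Y'_{\tau_1}\,dy)^{s'}]$, where $Y'$ is the forward solution with parameters $(-u,-v)$ started from $e^\eta$.

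We now replace $Y$ and $Y'$ by their versions driven by $\Xi^\circ$. By \eqref{eq:zeromode}, this produces the factor $e^{s(s-u-v)\Lambda/2}$ on the left and the factor $e^{s'(s'+u+v)\Lambda/2}$ on the right. Since
\[
s(s-u-v)-s'(s'+u+v)=c(s+s'),
\]
these cancel the term with $\Lambda$ in \eqref{eq:K}. The term $(s-s')\Delta/24$ is absorbed by the prefactors in \eqref{eq:T}.
\end{proof}

Recall $\lambda_j$ and $v_j$ from \eqref{eq:lambda}, and put $\lambda_0=-s$ and $u_j=(-1)^{j-1}u$. Then $-\lambda_j=-\lambda_{j-1}-c-u_j-v_j$. Set
\[
\cQ^k_\tau=Q_\tau^{v_1,-\lambda_1}\cdots Q_\tau^{v_k,-\lambda_k}.
\]
We apply Proposition~\ref{prop:add} $k$ times. When $k$ is even, the cubic terms cancel in pairs, and we obtain
\begin{equation}\label{eq:iterate}
\big(\cQ^k_{\tau_0}\nu\big)\,T^{u,v}_s=\cQ^k_{\tau_1}\big(\nu\,T^{u,v}_{-\lambda_k}\big).
\end{equation}

The operators $\cQ^k_\tau$ describe the measures of Definition~\ref{def:layers}. Indeed, let $L=L_\tau$ and
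\begin{equation}\label{eq:Bg}
B_j(x)=g_j(x/L)-\frac{cx^2}{2L}.
\end{equation}
By the Cameron--Martin theorem, this map sends $M^{v_j}_\tau(dg_j)$ to
\begin{equation}\label{eq:CM}
e^{-L(c^2/3+cv_j/2)}\,e^{-(c+v_j)B_j(L)}\,\P_{\rm BM}(dB_j).
\end{equation}
It also leaves the differences of consecutive curves unchanged. After normalization, $\cQ^k_\tau\delta_\eta$ is thus the law of the first curve under \eqref{eq:layers}. From now on, we identify $B_j$ with $g_j$ through \eqref{eq:Bg}, and likewise for the last curve $\eta$.

\begin{remark}\label{rem:stationary}
Let $c=s=0$ and $k=2$. Then $\lambda_2=0$, so $\cQ^2_\tau\nu$ depends on $\nu$ only through its total mass, which $T_0^{u,v}$ preserves. Identity \eqref{eq:iterate} then says that the two-layer measure is stationary for the open KPZ equation on a fixed interval, for all $u,v\in\R$. This is the stationarity statement proved in \cite{DGR,SY}.
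\end{remark}

\section{The limit of infinitely many layers}\label{sec:layers}

In this section, $c>0$, $L>0$ and $s\ge0$ are fixed. For $1\le m\le k$ and $\eta\in\cC_0$, consider the probability measure on $(g_m,\dots,g_k)$ whose density with respect to $W_L^{\otimes(k-m+1)}$ is proportional to $e^{-V}$, where
\begin{equation}\label{eq:V}
V=\sum_{j=m}^k\Big(c\int_0^1g_j\,dy+v_jg_j(1)+\lambda_j\log\int_0^1e^{g_{j+1}-g_j}\,dy\Big),\qquad g_{k+1}=\eta .
\end{equation}
We denote the law of its first curve $g_m$ by $\mu_m^{k,\eta}$. The case $m=1$ is the measure \eqref{eq:layers}.

\begin{lemma}\label{lem:density}
Let $K_m=c+|v|+|\lambda_m|$. For all $k$ and $\eta$,
\[
\frac{d\mu_m^{k,\eta}}{dW_L}(g)\le\frac{e^{K_m\|g\|_\infty}}{\int e^{-K_m\|g'\|_\infty}\,W_L(dg')}.
\]
\end{lemma}

\begin{proof}
As a function of $g_m$, the potential $V$ is $K_m$-Lipschitz in the supremum norm. This gives the bound for the conditional law of $g_m$ given the other curves, and hence for its marginal law.
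\end{proof}

The next lemma is the energy estimate. It uses no information on the last curve.

\begin{lemma}\label{lem:forget}
Suppose that $\lambda_j>0$ for all $j\ge m$, and let $k>m$. For all $\eta,\widetilde\eta\in\cC_0$ and every bounded function $f$ which is $1$-Lipschitz in the supremum norm,
\[
\big|\mu_m^{k,\eta}(f)-\mu_m^{k,\widetilde\eta}(f)\big|\le\varepsilon_k:=\lambda_kL\prod_{j=m+1}^{k-1}\Big(1+\frac2{\sqrt{\lambda_jL}}\Big)^{-1/2}.
\]
\end{lemma}

Since $\lambda_j\sim jc$, we have $\varepsilon_k\le Ce^{-\sqrt k/C}$.

\begin{proof}
We first construct a coupling, and then estimate its energy.

\medskip\noindent\textbf{Step 1.} Let $E\subset\cC_0$ be the space of piecewise linear functions on a fixed uniform grid, with the Euclidean norm $|\varphi|^2=L^{-1}\int_0^1(\varphi')^2\,dy$. Note that $\|\varphi\|_\infty\le\sqrt L\,|\varphi|$. The standard Gaussian measure on $E$ is the law of the linear interpolation of a sample from $W_L$, and $V$ is Lipschitz in the supremum norm. It therefore suffices to prove the lemma with $W_L$ replaced by this Gaussian measure, and then to refine the grid.

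On $E^{k-m+1}$, the potential $V$ is smooth, with bounded first and second derivatives. The measure under consideration is the unique invariant law of the Langevin equation
\[
dX=-(X+\nabla V(X))\,dr+\sqrt2\,dW .
\]
Let $\widetilde X$ solve the equation corresponding to $\widetilde\eta$, with the same Brownian motion $W$. By the Krylov--Bogolyubov argument, we may take the pair $(X,\widetilde X)$ to be stationary. The difference $D=X-\widetilde X$ is differentiable in time, and it is bounded because $\nabla V$ is bounded.

Let $\rho_j$ be the probability density on $[0,1]$ proportional to $e^{X_{j+1}-X_j}$, where $X_{k+1}=\eta$. Define $\widetilde\rho_j$ in the same way, and put $\delta_j=\rho_j-\widetilde\rho_j$. By stationarity, the time derivative of $|D_j|^2$ has mean zero. In view of \eqref{eq:V}, this means that
\begin{equation}\label{eq:energy}
\E|D_j|^2=\lambda_j\,\E\int\delta_jD_j\,dy-\lambda_{j-1}\,\E\int\delta_{j-1}D_j\,dy,
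\end{equation}
where the last term is absent for $j=m$.

\medskip\noindent\textbf{Step 2.} For $j<k$, the function $D_{j+1}-D_j$ differs from $\log(\rho_j/\widetilde\rho_j)$ by a constant. Pinsker's inequality gives
\[
\int\delta_j(D_{j+1}-D_j)\,dy=\int(\rho_j-\widetilde\rho_j)\log\frac{\rho_j}{\widetilde\rho_j}\,dy\ge\|\delta_j\|_{L^1}^2 .
\]
Set $e_j=\E\big[|D_j|^2+\lambda_j\|\delta_j\|_{L^1}^2\big]$ and $S_n=e_m+\dots+e_n$. Summing \eqref{eq:energy} from $j=m$ to $j=n$, we find for $m<n\le k$ that
\begin{equation}\label{eq:cacc}
S_{n-1}+\E|D_n|^2\le\lambda_n\,\E\int\delta_nD_n\,dy\le\lambda_n\sqrt L\;\E\big[|D_n|\,\|\delta_n\|_{L^1}\big].
\end{equation}

We use \eqref{eq:cacc} in two ways. For $n=k$, the trivial bound $\|\delta_k\|_{L^1}\le2$ yields
\[
S_{k-1}\le\E\big[2\lambda_k\sqrt L\,|D_k|-|D_k|^2\big]\le\lambda_k^2L .
\]
For $n<k$, the right side of \eqref{eq:cacc} is at most $\frac12\sqrt{\lambda_nL}\,e_n$, and so
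\[
S_n\ge\Big(1+\frac2{\sqrt{\lambda_nL}}\Big)S_{n-1}.
\]
Together, these bounds give $L\,e_m\le\varepsilon_k^2$. Since $\E\|D_m\|_\infty\le\sqrt{L\,e_m}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:limit}]
Adding a constant to $\eta$ does not change \eqref{eq:layers}, so we may assume that $\eta\in\cC_0$. Fix $m\ge2$ with $\lambda_j>0$ for all $j\ge m$, and let $(\eta_k)$ be any sequence in $\cC_0$.

For $k'>k$, conditioning on the curves with index larger than $k$ shows that $\mu_m^{k',\eta'}$ is a mixture of the measures $\mu_m^{k,\eta}$ over $\eta$. By Lemma~\ref{lem:forget}, the measures $\mu_m^{k,\eta_k}$ thus form a Cauchy sequence in the bounded Lipschitz metric. They converge weakly, and the limit does not depend on $(\eta_k)$.

The density of $\mu_1^{k,\eta_k}$ with respect to $W_L$ is proportional to $\int\Psi(g_1,g_m)\,\mu_m^{k,\eta_k}(dg_m)$. Here $\Psi$ is obtained by integrating the first $m-1$ factors of $e^{-V}$ over $g_2,\dots,g_{m-1}$. It does not depend on $k$, it is positive and continuous, and it is bounded by $Ce^{C(\|g_1\|_\infty+\|g_m\|_\infty)}$. By Lemma~\ref{lem:density}, these integrals converge for every $g_1$, and they are dominated by $Ce^{C\|g_1\|_\infty}$. Hence $\mu_1^{k,\eta_k}$ converges in total variation. As the sequence $(\eta_k)$ was arbitrary, the convergence is uniform in $\eta$.
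\end{proof}

The density bound of Lemma~\ref{lem:density} passes to the limit $\P^s_L$, and the constant $K_1$ does not depend on $L$. In particular, under $\P^s_L$ the variable $\|g_1\|_\infty$ has all exponential moments, uniformly for bounded $L$, and
\begin{equation}\label{eq:smallL}
\E^s_L\big[\|e^{g_1}-1\|_\infty^q\big]=O(L^{q/2})\qquad\text{as }L\downarrow0 .
\end{equation}

\section{The law of the solution}\label{sec:proofs}

We now return to $a=0$ and $c>0$, and prove our main results.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $s\ge0$ and $\tau_1<0$, and abbreviate $T_s=T_s^{u,v}$. We split the proof into three steps.

\medskip\noindent\textbf{Step 1.} We show that, for every $\tau_0<\tau_1$, there is a constant $\kappa\in(0,\infty)$ with
\begin{equation}\label{eq:propagate}
\P^s_{L_{\tau_0}}T_s=\kappa\,\P^s_{L_{\tau_1}}.
\end{equation}
For even $k$, let $\mu_k$ be the normalization of $\cQ^k_{\tau_0}\delta_0$. By Lemma~\ref{lem:basic}, we have $0<T_s1(g)\le Ce^{s\|g\|_\infty}$. Proposition~\ref{prop:limit} and Lemma~\ref{lem:density} therefore show that the measures $\mu_kT_s$ are finite, and that they converge in total variation to the nonzero measure $\P^s_{L_{\tau_0}}T_s$.

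On the other hand, by \eqref{eq:iterate}, $\mu_kT_s$ is a constant multiple of $\int\nu_k(d\eta)\,\cQ^k_{\tau_1}\delta_\eta$, where $\nu_k=\delta_0T_{-\lambda_k}$. After normalization, it is thus a mixture over $\eta$ of the laws of the first curve under $\P^s_{L_{\tau_1},k,\eta}$. The convergence in Proposition~\ref{prop:limit} is uniform in $\eta$, so these mixtures converge to $\P^s_{L_{\tau_1}}$. This proves \eqref{eq:propagate}.

\medskip\noindent\textbf{Step 2.} We send $\tau_0$ to $-\infty$. Let $\wY^{\tau_0}$ start from $e^g$, where $g$ has the law $\P^s_{L_{\tau_0}}$ and is independent of the noise. By \eqref{eq:propagate}, for every bounded continuous $\psi$,
\[
\E\big[\wY^{\tau_0}_{\tau_1}(0)^s\,\psi(\pi\wY^{\tau_0}_{\tau_1})\big]=\E\big[\wY^{\tau_0}_{\tau_1}(0)^s\big]\;\E^s_{L_{\tau_1}}[\psi(g_1)].
\]
By \eqref{eq:smallL}, Lemma~\ref{lem:tip} applies for every $q$. Letting $\tau_0\to-\infty$, we obtain
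\begin{equation}\label{eq:tilt}
\E\big[\wY^*_{\tau_1}(0)^s\,\psi(\pi\wY^*_{\tau_1})\big]=\E\big[\wY^*_{\tau_1}(0)^s\big]\;\E^s_{L_{\tau_1}}[\psi(g_1)].
\end{equation}
This is an identity between finite measures, so it holds for all nonnegative measurable $\psi$. In view of \eqref{eq:H} and \eqref{eq:Bg}, it is the statement \eqref{eq:main1}.

\medskip\noindent\textbf{Step 3.} We compute the moments of the height. Let $m_\tau=\int_0^1\wY^*_\tau\,dy$. This is a positive continuous semimartingale, with drift $-L_\tau\,\theta(\wY^*_\tau-m_\tau)$ and with quadratic variation growing at the rate $L_\tau\big(\int_0^1(\wY_\tau^*)^2\,dy-m_\tau^2\big)$. By It\^o's formula, the process
\[
m_\tau^s-\int^\tau L_\sigma\,m_\sigma^s\,\Phi_s(\sigma)\,d\sigma
\]
is a local martingale. Here $\Phi_s(\sigma)$ is the functional $\Phi_s$ of Theorem~\ref{thm:main}, evaluated at $w(x)=\wY^*_\sigma(x/L_\sigma)/\wY^*_\sigma(0)$.

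Note that $m_\sigma=\wY^*_\sigma(0)\langle w\rangle$. We apply \eqref{eq:tilt} with the exponents $s$ and $2s$, together with Lemma~\ref{lem:density}. This shows that the drift and the quadratic variation of $m^s$ are integrable on compact time intervals, so the local martingale is a martingale. It also gives
\[
\E[m_\sigma^s]=\E\big[\wY^*_\sigma(0)^s\big]\,\E^s_{L_\sigma}[\langle w\rangle^s],\qquad
\E[m_\sigma^s\,\Phi_s(\sigma)]=\E\big[\wY^*_\sigma(0)^s\big]\,\E^s_{L_\sigma}[\langle w\rangle^s\Phi_s].
\]
Consequently,
\[
\log\E[m_{\tau_1}^s]-\log\E[m_{\tau_0}^s]=\int_{\tau_0}^{\tau_1}\frac{\E^s_{L_\sigma}[\langle w\rangle^s\Phi_s]}{\E^s_{L_\sigma}[\langle w\rangle^s]}\,L_\sigma\,d\sigma .
\]
As $\tau_0\to-\infty$, we have $\E[m_{\tau_0}^s]\to1$ by Lemma~\ref{lem:tip}. The ratio in the integral is $O(\sqrt{L_\sigma})$ by \eqref{eq:smallL}, so the integral converges absolutely. Since $L_\sigma\,d\sigma=dL/(cL)$, we arrive at \eqref{eq:main2}.
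\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moments}]
Let $k$ be even and $s=kc$, so that $\lambda_k=0$. Then $\cQ^k_\tau\nu$ depends on $\nu$ only through its total mass, and $T_0^{u,v}$ preserves this mass. Identity \eqref{eq:iterate} becomes
\[
(\cQ^k_{\tau_0}\delta_0)\,T_s^{u,v}=\cQ^k_{\tau_1}\delta_0 .
\]
Let $\mathcal N_\tau$ be the total mass of $\cQ^k_\tau\delta_0$. Comparing masses and recalling \eqref{eq:T}, we get
\[
\mathcal N_{\tau_0}\,e^{s(t-t_0)/24}\,\E\big[\wY^{\tau_0}_{\tau_1}(0)^s\big]=\mathcal N_{\tau_1},
\]
where $\wY^{\tau_0}$ starts from $e^g$, and $g$ has the normalized law $\cQ^k_{\tau_0}\delta_0$.

As $\tau_0\to-\infty$, the variance $L_{\tau_0}$ of the Brownian motions tends to zero, and hence $\mathcal N_{\tau_0}\to1$. By Lemmas~\ref{lem:density} and~\ref{lem:tip}, the expectation converges to $\E[e^{sH(t,0)}]$. Finally, since $v_1+\dots+v_k=0$, formula \eqref{eq:CM} with $L=ct$ gives
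\[
\mathcal N_{\tau_1}=e^{-kLc^2/3}\,\mathcal Z^s_{L,k,0}=e^{-sc^2t/3}\,\mathcal Z^s_{ct,k,0}.
\]
This proves \eqref{eq:moments}.
\end{proof}

\end{document}
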